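\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lcs}{\mathrm{LCS}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ulam}{\mathrm{S}^{\mathrm{U}}}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{On the Average Distortion of the Ulam Metric\\ and Data-Dependent LSH for Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ulam distance between two permutations of $n$ elements is $n$ minus the length of their longest common subsequence. It resists locality-sensitive hashing (LSH): the associated similarity has polynomial LSH distortion, and every bi-Lipschitz embedding of the distance into $\ell_1$ has distortion $\Omega(\log n/\log\log n)$.

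We prove that the Ulam metric nevertheless embeds into $\ell_1$ with \emph{average} distortion at most $12$, for every $n$ and every distribution over permutations. The embedding is explicit, depends on a single permutation from the support of the distribution, and takes $O(n\log n)$ time to evaluate. It yields a data-dependent LSH whose exponent at approximation $c$ is $16/c$, within a constant factor of the exponent for Hamming space. For each $\varepsilon>0$, we obtain constant-factor near neighbor search among $N$ permutations with space $O(nN+N^{1+\varepsilon})$ and query time $O(n\log n\log N)$. The best published approximation with polynomial space and query time $N^{\varepsilon}\mathrm{poly}(n)$ was $O(\log\log n)$.
\end{abstract}

\section{Introduction}

Locality-sensitive hashing (LSH) owes much of its importance to near neighbor search. In Hamming space, it finds a $c$-approximate near neighbor among $N$ points with about $N^{1/c}$ hash evaluations and $N^{1+1/c}$ space, whatever the dimension~\cite{IM98}. One would like the same guarantee for permutations under the Ulam distance $d(\pi,\sigma)=n-\lcs(\pi,\sigma)$, which is a basic measure of disagreement between rankings and a central special case of edit distance.

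Several lower bounds stand in the way. Chierichetti, Giacchini, Kumar, and Tani~\cite{CGKT26} asked how well collision probabilities can approximate the Ulam similarity $\ulam=\lcs/n$. They placed the best multiplicative error, called the LSH distortion~\cite{CKPT19}, between $\Omega(n^{0.12})$ and $O(n/\sqrt{\log n})$. For the distance, embeddings into $\ell_1$ and sketches of constant size must both lose a factor of $\Omega(\log n/\log\log n)$~\cite{AK10}.

These bounds concern schemes that are accurate on every pair. A search structure needs less. It must keep every close pair together, but it only has to separate the query from a \emph{typical} point of a dataset that it has already seen. The corresponding geometric question is whether there is a constant $D$ such that every distribution $\mu$ on permutations admits a map $f$ into $\ell_1$ with
\begin{equation}\label{eq:avg}
\forall \pi,\sigma:\ \|f(\pi)-f(\sigma)\|_1\le d(\pi,\sigma)
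\qquad\text{and}\qquad
\E_{\pi,\sigma\sim\mu}\|f(\pi)-f(\sigma)\|_1\ \ge\ \frac1D\E_{\pi,\sigma\sim\mu} d(\pi,\sigma).
\end{equation}
The least such $D$ is the \emph{average distortion} into $\ell_1$. It is $\Omega(\log N)$ for $N$-vertex bounded-degree expanders~\cite{LLR95}, and $\Omega(\log n)$ for edit distance on $\{0,1\}^n$~\cite{KR09}.

\paragraph{Our contributions.}
We answer this question affirmatively and derive its algorithmic consequences.
\begin{itemize}
\item The Ulam metric embeds into $\ell_1$ with average distortion at most $12$ (Theorem~\ref{thm:avg}). It therefore satisfies the same spectral gap inequality as $\ell_1$, up to a factor of $12$, and expanders need distortion $\Omega(\log N)$ to embed into it, however long the permutations are (Corollary~\ref{cor:gap}).
\item The Ulam metric has a one-bit data-dependent LSH whose exponent is arbitrarily close to $16/c$ (Theorem~\ref{thm:lsh} and Corollary~\ref{cor:sensitive}).
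\item For every $c>16$, the $c$-approximate near neighbor problem can be solved with space $\widetilde O(nN+N^{1+16/c})$ and query time $\widetilde O(nN^{16/c})$. Alternatively, the query time can be $O(n\log n\log N)$ with space $\widetilde O(nN+N^{1+\xi})$, or the space can be $O(nN+N\log N)$ with query time $\widetilde O(nN^{\xi})$. Here $\xi=O(\log c/c)$ as $c$ grows (Theorem~\ref{thm:ann}).
\end{itemize}
These results hold for all strings without repeated symbols, and not only for permutations. They measure error relative to the distance, so they do not narrow the gap in~\cite{CGKT26}. What they show is that the known barriers to hashing permutations cost only a constant factor in near neighbor search.

\paragraph{Techniques.}
The core of the paper is a substitute for subtraction. To each pair of permutations we assign a vector $G(\tau,\pi)$ that changes sign when its arguments are exchanged, is Lipschitz in each argument, and has $\ell_1$ norm at least $d(\tau,\pi)$. To build it, we scan $\pi$ with a priority queue ordered by $\tau$. Each symbol is inserted twice, and then the maximum is deleted once. We compare the final contents with those obtained when $\tau$ and $\pi$ exchange roles. Removing a symbol from the input alters the outcome in at most two coordinates, and this is why no logarithmic factor appears.

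The embedding is $\pi\mapsto G(\tau,\pi)/8$ for a center $\tau$ drawn from the data. A fixed center can collapse many distances. However, antisymmetry forces one member of every triple, used as a center, to separate the other two. Since three independent samples are exchangeable, a random center works on average.

Several ingredients are borrowed. The queue routine is the unweighted case of a known algorithm for $\ell_1$ isotonic regression; see Rote~\cite{Rot19}. For normed spaces, average embeddings have been built by applying an odd map around a well-chosen center~\cite{Mat97,Nao21,KNT21}, and $G$ plays the part of that map. We turn vectors into bits with the parity tests of Kushilevitz, Ostrovsky, and Rabani~\cite{KOR00}. Our search trees follow~\cite{IM98,ANNRW18,KNT21,JWZ24}, combined with ideas from searching with errors~\cite{RMKWS80} and from multi-probe hashing~\cite{Pan06}.

\paragraph{Related work.}
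Charikar and Krauthgamer~\cite{CK06} embedded the Ulam metric into $\ell_1$ with distortion $O(\log n)$. Andoni, Indyk, and Krauthgamer~\cite{AIK09} used iterated products of normed spaces to obtain near neighbor search with approximation $O(\log\log n)$, polynomial space, and query time $N^{\varepsilon}\mathrm{poly}(n)$. To our knowledge, theirs is the best published approximation with these resources. For general edit distance, McCauley~\cite{McC21} gave an LSH with exponent $1/c$ and an overhead exponential in the search radius, and Andoni and Nosatzki~\cite{AN25} achieved polylogarithmic approximation.

Average distortion in the sense of~\eqref{eq:avg} goes back to Rabinovich~\cite{Rab08}. Andoni and Cheikhi~\cite{AC21} and Kush, Nikolov, and Tang~\cite{KNT21} gave general reductions from near neighbor search to efficient average embeddings. We argue directly, which gives an explicit exponent and also covers the two ends of the time--space trade-off. Hamming space is isometric to a subset of the Ulam metric. Its best known exponent is $1/(2c-1)$~\cite{AR15}, and this is optimal for data-dependent hashing in the model of~\cite{AR16}. An exponent $o(1/c)$ for permutations would thus improve on the best known bound for bit strings.

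\paragraph{Outline.}
Section~\ref{sec:notation} fixes notation and Section~\ref{sec:defs} states the problems. Section~\ref{sec:map} constructs the map $G$. We use it to bound the average distortion in Section~\ref{sec:avg} and to build hash functions in Section~\ref{sec:lsh}. The data structures are in Section~\ref{sec:ann}.

\section{Notation}\label{sec:notation}

\paragraph{Permutations and Strings.}
Throughout, $n\ge2$. Let $\bT_n$ be the set of strings over $[n]=\{1,\dots,n\}$ in which no symbol is repeated. The set $\bS_n$ of permutations, written in one-line form, is a subset of $\bT_n$. For $\pi\in\bT_n$, let $A(\pi)$ be its set of symbols and $|\pi|$ its length. We write $x<_\pi y$ when $x$ precedes $y$ in $\pi$. The length of a longest common subsequence of $\pi$ and $\sigma$ is $\lcs(\pi,\sigma)$.

\paragraph{Vectors.}
The unit vector of a symbol $x$ is $e_x$, and $\one_C=\sum_{x\in C}e_x$ for $C\subseteq[n]$. A multiset of symbols is identified with its vector of multiplicities. For $u\in\{-2,\dots,2\}^n$, the \emph{unary encoding} $\widehat u\in\{0,1\}^{4n}$ lists the bits $\one[u_x\ge j]$ for $x\in[n]$ and $j\in\{-1,0,1,2\}$. It satisfies $\|\widehat u-\widehat v\|_1=\|u-v\|_1$.

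\paragraph{Computation.}
Space is counted in words, each holding a symbol or a pointer. Arithmetic operations and biased coin flips take unit time. The notation $\widetilde O$ hides factors polylogarithmic in $n$ and $N$.

\section{Average Distortion, LSH, and Near Neighbors}\label{sec:defs}

\paragraph{Ulam Distance.}
For $\pi,\sigma\in\bT_n$, put
\[
d(\pi,\sigma):=|A(\pi)\cup A(\sigma)|-\lcs(\pi,\sigma).
\]
This is the least number of insertions, deletions, and moves of single symbols that turn $\pi$ into $\sigma$, because the symbols left untouched form a common subsequence. In particular, $d$ is a metric. It equals the Ulam distance on $\bS_n$, and on $\bT_n$ it is within a factor of two of the usual edit distance. It can be computed in time $O(n\log n)$ by finding a longest increasing subsequence.

The Hamming cube $\{0,1\}^{\lfloor n/2\rfloor}$ embeds isometrically into $\bS_n$: start from the identity, and exchange $2i-1$ with $2i$ whenever the $i$th bit is $1$.

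\begin{definition}[Average distortion]
A map $f:\bT_n\to\ell_1$ has \emph{average distortion at most $D$} for a distribution $\mu$ if it satisfies~\eqref{eq:avg}, where $\pi$ and $\sigma$ are drawn independently.
\end{definition}

\begin{definition}[Data-dependent LSH~\cite{JWZ24}]
A distribution $\cH$ over functions on $\bT_n$ is \emph{$(r,cr,p_1,p_2)$-sensitive for $\mu$} if:
\begin{description}
\item[(a)] $\Pr_{h\sim\cH}[h(\pi)=h(\sigma)]\ge p_1$ whenever $d(\pi,\sigma)\le r$;
\item[(b)] $\Pr_{h\sim\cH,\,p\sim\mu}[h(q)=h(p)\text{ and }d(q,p)>cr]\le p_2$ for every $q\in\bT_n$.
\end{description}
Its \emph{exponent} is $\ln(1/p_1)/\ln(1/p_2)$.
\end{definition}

\begin{definition}[Near neighbor search]
In the \emph{$(c,r)$-near neighbor problem}, a set $P\subseteq\bT_n$ of size $N$ is preprocessed into a randomized data structure. For each fixed query $q\in\bT_n$ that is within distance $r$ of some point of $P$, the structure must return a point of $P$ within distance $cr$ of $q$ with probability at least $2/3$.
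\end{definition}

Solving this problem for $r=1/(2c)$ and for the powers of $1+\varepsilon$ in $[1,(1+\varepsilon)n]$ gives a $(1+\varepsilon)c$-approximate \emph{nearest} neighbor. For $0<\varepsilon\le1$, the overhead is $O(\varepsilon^{-1}\log n)$.

\paragraph{Parity Tests.}
For a scale $R>0$, let $\psi(t):=\frac12(1-e^{-t/R})$. On $[0,\infty)$ this function is increasing and subadditive, and
\begin{equation}\label{eq:psi}
\frac t{2R}\Bigl(1-\frac t{2R}\Bigr)\le\psi(t)\le\frac t{2R},
\qquad
1-\psi(t)\ge e^{-t/(2R)}.
\end{equation}
The last inequality is the AM--GM inequality for $1$ and $e^{-t/R}$. A \emph{parity test at scale $R$} is the following random function $\chi:\{-2,\dots,2\}^n\to\{0,1\}$. Select each of the $4n$ unary coordinates independently with probability $\psi(1)$, and let $\chi(u)$ be the sum modulo $2$ of the selected bits of $\widehat u$.

\begin{lemma}[\cite{KOR00}]\label{lem:parity}
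For all $u,v\in\{-2,\dots,2\}^n$, we have $\Pr_\chi[\chi(u)\ne\chi(v)]=\psi(\|u-v\|_1)$.
\end{lemma}
\begin{proof}
The encodings differ in $k=\|u-v\|_1$ coordinates. An odd number of these is selected with probability $\frac12\bigl(1-(1-2\psi(1))^k\bigr)=\psi(k)$.
\end{proof}

\section{An Antisymmetric Map for Ulam Distance}\label{sec:map}

All later sections rest on the next theorem.

\begin{theorem}\label{thm:map}
There is a map $G:\bT_n\times\bT_n\to\{-2,\dots,2\}^n$, computable in time $O(n\log n)$, such that for all $\tau,\pi,\sigma\in\bT_n$:
\begin{description}
\item[(a) Antisymmetry:] $G(\tau,\pi)=-G(\pi,\tau)$;
\item[(b) Separation:] $\|G(\tau,\pi)\|_1\ge d(\tau,\pi)$;
\item[(c) Stability:] $\|G(\tau,\pi)-G(\tau,\sigma)\|_1\le 8\,d(\pi,\sigma)$.
\end{description}
\end{theorem}

Given $\tau,\pi\in\bT_n$, let $C=A(\tau)\cap A(\pi)$. Start with an empty multiset $Q$, which we call the queue. For each $x\in C$, in the order of $\pi$, perform the following \emph{step}:
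\begin{enumerate}
\item insert two copies of $x$ into $Q$;
\item delete one copy of the largest symbol in $Q$ with respect to $<_\tau$.
\end{enumerate}
With $Q$ denoting the final queue, define
\[
g(\tau,\pi):=\one_C-Q\in\{-1,0,1\}^n .
\]
Thus a symbol of $C$ receives the value $1$, $0$, or $-1$ according as zero, one, or two of its copies survive. Finally, set
\[
G(\tau,\pi):=g(\tau,\pi)-g(\pi,\tau)+\one_{A(\pi)}-\one_{A(\tau)}.
\]
The last two terms cancel for permutations. For instance, $\tau=(1,2,3,4)$ and $\pi=(3,1,4,2)$ give $g(\tau,\pi)=(-1,-1,1,1)$ and $g(\pi,\tau)=(0,1,-1,0)$.

\begin{lemma}\label{lem:structure}
Let $g=g(\tau,\pi)$, and let $\phi(x)$ be the symbol deleted during the step of $x\in C$.
\begin{description}
\item[(a)] We have $g=\sum_{x\in C}(e_{\phi(x)}-e_x)$. Moreover, $\phi(x)\le_\pi x$ and $x\le_\tau\phi(x)$ for each $x\in C$.
\item[(b)] If $x,y\in C$ satisfy $y<_\pi x$ and $x<_\tau y$, then $g_y=1$ or $g_x=-1$. In particular, $g_x\le g_y$.
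\end{description}
\end{lemma}
\begin{proof}
The final queue is $\sum_{x\in C}(2e_x-e_{\phi(x)})$, which gives the formula in (a). When $\phi(x)$ is deleted, it has already been inserted, and it is the maximum of a queue that contains $x$. This gives the two inequalities.

For (b), suppose that $g_y\ne1$, so that a copy of $y$ survives. Since $y<_\pi x$, this copy is in the queue from before the insertion of $x$ until the end. Since $x<_\tau y$, the symbol $x$ is never the maximum. Both copies of $x$ survive, and $g_x=-1$.
\end{proof}

\begin{lemma}\label{lem:separation}
For all $\tau,\pi\in\bT_n$, we have $\|g(\tau,\pi)-g(\pi,\tau)\|_1\ge|C|-\lcs(\tau,\pi)$.
\end{lemma}
\begin{proof}
Write $g=g(\tau,\pi)$, $g'=g(\pi,\tau)$, and $k=|C|-\lcs(\tau,\pi)$. By Lemma~\ref{lem:structure}(b), no two symbols of $\{x\in C:g_x=0\}$ are ordered differently by $\tau$ and $\pi$. These symbols form a common subsequence, so $\|g\|_2^2\ge k$. By symmetry, $\|g'\|_2^2\ge k$.

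Next, apply Lemma~\ref{lem:structure}(a) with $\tau$ and $\pi$ exchanged. It gives $g'=\sum_{x\in C}(e_{\phi'(x)}-e_x)$, where $\phi'(x)\le_\tau x$ and $x\le_\pi\phi'(x)$. If $\phi'(x)\ne x$, then $x<_\pi\phi'(x)$ and $\phi'(x)<_\tau x$, so Lemma~\ref{lem:structure}(b) yields $g_{\phi'(x)}\le g_x$. Therefore
\[
\langle g,g'\rangle=\sum_{x\in C}\bigl(g_{\phi'(x)}-g_x\bigr)\le0 .
\]
The entries of $g-g'$ have absolute value at most $2$, and hence
\[
2\|g-g'\|_1\ \ge\ \|g-g'\|_2^2\ \ge\ \|g\|_2^2+\|g'\|_2^2\ \ge\ 2k.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:stability}
Let $\pi^-$ be obtained from $\pi$ by deleting one symbol $z$. For every $\tau\in\bT_n$,
\[
\|g(\tau,\pi)-g(\tau,\pi^-)\|_1\le2
\qquad\text{and}\qquad
\|g(\pi,\tau)-g(\pi^-,\tau)\|_1\le2 .
\]
\end{lemma}
\begin{proof}
The map $g$ depends only on the restrictions of its arguments to their common symbols. So there is nothing to prove if $z\notin A(\tau)$. Otherwise, deleting $z$ from either argument has the same effect, and the second inequality is the first with the two strings exchanged.

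To prove the first inequality, run the processes for $(\tau,\pi)$ and $(\tau,\pi^-)$ side by side, with queues $Q$ and $Q^-$. The second process does nothing during the step of $z$. Before that step, $Q=Q^-$. We claim that after that step, and after each later one, $Q-Q^-$ has one of the forms
\[
\text{(I)}\quad e_y\ \text{ for some symbol }y,
\qquad\qquad
\text{(II)}\quad 2e_z-e_y\ \text{ for some symbol }y>_\tau z .
\]
Immediately after the step of $z$, the difference is $2e_z-e_{\phi(z)}$ with $\phi(z)\ge_\tau z$, so the claim holds.

Consider a later step. The insertions do not change the difference. Let $m$ and $m^-$ be the maxima of $Q$ and $Q^-$ after the insertions. The deletions add $e_{m^-}-e_m$ to the difference, so we may assume that $m\ne m^-$.
\begin{description}
\item[Case I.] Here $Q=Q^-+e_y$, so $m\ne m^-$ forces $m=y$. The new difference is $e_{m^-}$, which has form (I).
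\item[Case II.] Here $Q$ contains $z$ and $Q^-$ contains $y$, so $m^-\ge_\tau y>_\tau z$. Every symbol of $Q$ other than $z$ also lies in $Q^-$. Thus $m\le_\tau m^-$, and $m\ne m^-$ implies that $m^-$ is absent from $Q$. The only symbol of $Q^-$ that can be absent from $Q$ is $y$, so $m^-=y$. The new difference is $2e_z-e_m$ with $m\ge_\tau z$. It has form (I) if $m=z$ and form (II) otherwise.
\end{description}
This proves the claim. At the end of the two processes,
\[
g(\tau,\pi)-g(\tau,\pi^-)=e_z-(Q-Q^-),
\]
which equals $e_z-e_y$ or $e_y-e_z$ for some $y$. Its norm is at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:map}]
Each evaluation of $g$ takes $O(n)$ heap operations, and antisymmetry is immediate from the definition.

The vector $g(\tau,\pi)-g(\pi,\tau)$ is supported on $C$, while $\one_{A(\pi)}-\one_{A(\tau)}$ is supported on the symmetric difference $A(\pi)\triangle A(\tau)$. Hence the entries of $G$ lie in $\{-2,\dots,2\}$, and Lemma~\ref{lem:separation} gives
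\[
\|G(\tau,\pi)\|_1\ge|A(\pi)\triangle A(\tau)|+|C|-\lcs(\tau,\pi)=d(\tau,\pi).
\]

For stability, let $j=|A(\pi)\triangle A(\sigma)|$ and $k=|A(\pi)\cap A(\sigma)|-\lcs(\pi,\sigma)$, so that $d(\pi,\sigma)=j+k$. Reducing both $\pi$ and $\sigma$ to a fixed longest common subsequence takes $|\pi|+|\sigma|-2\lcs(\pi,\sigma)=j+2k$ deletions in total. By Lemma~\ref{lem:stability}, each deletion changes $g(\tau,\cdot)-g(\cdot,\tau)$ by at most $4$ in $\ell_1$. Since $\|\one_{A(\pi)}-\one_{A(\sigma)}\|_1=j$, we obtain
\[
\|G(\tau,\pi)-G(\tau,\sigma)\|_1\le4(j+2k)+j\le8\,d(\pi,\sigma).\qedhere
\]
\end{proof}

\section{Upper Bound on the Average Distortion}\label{sec:avg}

We can now establish the main geometric result. For $\tau\in\bT_n$, let $f_\tau(\pi):=G(\tau,\pi)/8$.

\begin{theorem}\label{thm:avg}
For every distribution $\mu$ on $\bT_n$, there is a $\tau$ in the support of $\mu$ such that $f_\tau:\bT_n\to\ell_1^n$ has average distortion at most $12$ for $\mu$.
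\end{theorem}

\begin{lemma}\label{lem:triple}
For all $\tau,\pi,\sigma\in\bT_n$,
\[
\|f_\tau(\pi)-f_\tau(\sigma)\|_1+\|f_\pi(\sigma)-f_\pi(\tau)\|_1+\|f_\sigma(\tau)-f_\sigma(\pi)\|_1\ \ge\ \tfrac14\,d(\tau,\pi).
\]
\end{lemma}
\begin{proof}
Let $u=G(\tau,\pi)$, $v=G(\pi,\sigma)$, and $w=G(\sigma,\tau)$. By antisymmetry, the three differences are $(u+w)/8$, $(v+u)/8$, and $(w+v)/8$. The first plus the second minus the third equals $u/4$. Now use the triangle inequality and $\|u\|_1\ge d(\tau,\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
Each $f_\tau$ is $1$-Lipschitz by Theorem~\ref{thm:map}(c). Draw $\tau,\pi,\sigma$ independently from $\mu$. The three terms on the left of Lemma~\ref{lem:triple} have the same distribution, so
\[
\E_{\tau,\pi,\sigma}\|f_\tau(\pi)-f_\tau(\sigma)\|_1\ \ge\ \frac1{12}\E_{\pi,\sigma}d(\pi,\sigma).
\]
Some $\tau$ in the support of $\mu$ does at least as well as the average.
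\end{proof}

The theorem can be restated in terms of the Ulam similarity.

\begin{corollary}
For every distribution $\mu$ on $\bS_n$, there is a random hash function $h$ whose collision probability $S'(\pi,\sigma)=\Pr[h(\pi)=h(\sigma)]$ satisfies $S'\ge\ulam$ on all pairs and
\[
\E_{\pi,\sigma\sim\mu}\bigl[1-S'(\pi,\sigma)\bigr]\ \ge\ \frac1{12}\E_{\pi,\sigma\sim\mu}\bigl[1-\ulam(\pi,\sigma)\bigr].
\]
\end{corollary}
\begin{proof}
Take $\tau$ from Theorem~\ref{thm:avg}. With probability $1/2$, let $h$ be constant. Otherwise, let $h$ read a uniformly random coordinate of the unary encoding of $G(\tau,\cdot)$. Then $1-S'(\pi,\sigma)=\|f_\tau(\pi)-f_\tau(\sigma)\|_1/n$, whereas $1-\ulam(\pi,\sigma)=d(\pi,\sigma)/n$.
\end{proof}

\begin{corollary}\label{cor:gap}
Let $(V,E)$ be a regular graph whose normalized adjacency matrix has second largest eigenvalue $\lambda<1$. For every $n$ and every family $(\pi_i)_{i\in V}$ in $\bT_n$,
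\[
\E_{i,j\in V}d(\pi_i,\pi_j)\ \le\ \frac{12}{1-\lambda}\E_{\{i,j\}\in E}d(\pi_i,\pi_j).
\]
In particular, bounded-degree expanders on $N$ vertices require bi-Lipschitz distortion $\Omega(\log N)$ in the Ulam metric, uniformly in $n$.
\end{corollary}
\begin{proof}
Every $\varphi:V\to\{0,1\}$ satisfies the spectral inequality
\[
\E_{i,j\in V}|\varphi(i)-\varphi(j)|\le\frac1{1-\lambda}\E_{\{i,j\}\in E}|\varphi(i)-\varphi(j)|,
\]
because the absolute differences equal their squares. Let $\mu$ be the law of $\pi_i$ for uniform $i\in V$, and take $\tau$ from Theorem~\ref{thm:avg}. Sum the spectral inequality over the unary coordinates of $G(\tau,\pi_i)$, and apply the two parts of~\eqref{eq:avg}. The last assertion follows because the average distance in a bounded-degree graph is $\Omega(\log N)$.
\end{proof}

The order $\log N$ is tight. Every $N$-point metric embeds into $\ell_1$ with distortion $O(\log N)$~\cite{Bou85}, and hence, after scaling, into a sufficiently large Hamming cube and into some $\bS_n$.

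\section{Data-Dependent LSH for Ulam Distance}\label{sec:lsh}

Near neighbor search calls for a guarantee at one distance scale that holds for every query, including queries unrelated to $\mu$. Given $\mu$ and $R>0$, let $\cH_{\mu,R}$ be the law of
\[
h(\pi):=\chi\bigl(G(\tau,\pi)\bigr),
\]
where the \emph{pivot} $\tau\sim\mu$ and the parity test $\chi$ at scale $R$ are independent.

\begin{theorem}\label{thm:lsh}
For every $\mu$ and $R$, a function $h\sim\cH_{\mu,R}$ has the following properties.
\begin{description}
\item[(a)] For all $\pi,\sigma\in\bT_n$, we have $\Pr_h[h(\pi)\ne h(\sigma)]\le\psi\bigl(8\,d(\pi,\sigma)\bigr)$.
\item[(b)] For every $q\in\bT_n$, we have $\Pr_{h,\,p\sim\mu}[h(q)\ne h(p)]\ge\frac14\E_{p\sim\mu}\psi\bigl(2\,d(q,p)\bigr)$.
\end{description}
\end{theorem}

\begin{lemma}\label{lem:sum}
If $u$ and $u'$ are independent and identically distributed in $\{-2,\dots,2\}^n$, then
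\[
\E\psi(\|u+u'\|_1)\ge\tfrac12\E\psi(2\|u\|_1).
\]
\end{lemma}
\begin{proof}
Fix a parity test $\chi$. Let $\alpha=\Pr[\chi(u)=1]$, $\beta=\Pr[\chi(-u)=1]$, and $t=\alpha+\beta$. By independence,
\[
\Pr[\chi(u)\ne\chi(-u')]=t-2\alpha\beta\ \ge\ \tfrac12\,t(2-t)\ \ge\ \tfrac12\min\{t,2-t\}.
\]
If $\chi(u)\ne\chi(-u)$, then one of these bits is $1$ and one is $0$. Two union bounds therefore give $\Pr[\chi(u)\ne\chi(-u)]\le\min\{t,2-t\}$. Combine the two estimates, average over $\chi$, and apply Lemma~\ref{lem:parity} to both sides.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsh}]
Part (a) follows from Lemma~\ref{lem:parity} and Theorem~\ref{thm:map}(c). For (b), draw $\tau,p\sim\mu$ independently. The probability in question is
\[
\gamma:=\E\psi\bigl(\|G(\tau,q)-G(\tau,p)\|_1\bigr).
\]
By antisymmetry,
\[
G(\tau,q)+G(p,q)=\bigl[G(\tau,q)-G(\tau,p)\bigr]+\bigl[G(p,q)-G(p,\tau)\bigr].
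\]
The two brackets have the same distribution, and $\psi$ is increasing and subadditive. Hence $\E\psi(\|G(\tau,q)+G(p,q)\|_1)\le2\gamma$. The vectors $G(\tau,q)$ and $G(p,q)$ are independent and identically distributed, so Lemma~\ref{lem:sum} and Theorem~\ref{thm:map}(b) give
\[
2\gamma\ \ge\ \tfrac12\E\psi\bigl(2\|G(p,q)\|_1\bigr)\ \ge\ \tfrac12\E\psi\bigl(2\,d(q,p)\bigr).\qedhere
\]
\end{proof}

For the rest of the paper, fix $r>0$ and $c>1$. Call a string \emph{far} from $q$ if its distance to $q$ exceeds $cr$. For $\theta\in[0,1)$, define
\[
s:=\tfrac14\psi(2cr),\qquad\kappa_\theta:=\frac1{1+(1-\theta)s}.
\]

\begin{lemma}\label{lem:step}
Fix $q\in\bT_n$. Draw $h\sim\cH_{\mu,R}$ with pivot $\tau$, and draw $p\sim\mu$ independently. Let $Y=1$ if $h(p)=h(q)$, and $Y=\theta$ otherwise. Then
\[
\E\bigl[Y\cdot\one[p\text{ is far}]\bigr]\le\kappa_\theta
\qquad\text{and}\qquad
\E\bigl[Y\cdot\one[\tau\text{ is far}]\bigr]\le\kappa_\theta .
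\]
\end{lemma}
\begin{proof}
Let $y$ be the $\mu$-mass of the far strings. Both expectations are at most $y$. Both are also at most $\E Y$, which is at most $1-(1-\theta)sy$ by Theorem~\ref{thm:lsh}(b). The smaller of these two bounds is at most $\kappa_\theta$.
\end{proof}

We will take $R=cr/\eta$ with $0<\eta\le1/4$. Then~\eqref{eq:psi} gives $\eta(1-\eta)/4\le s\le\eta/4$. Together with $\ln(1+t)\ge t/(1+t)$, this yields
\begin{equation}\label{eq:params}
\psi(8r)\le\frac{4\eta}c,
\qquad
1-\psi(8r)\ge e^{-4\eta/c},
\qquad
\ln\frac1{\kappa_\theta}\ge(1-\theta)\,\frac\eta4\cdot\frac{1-\eta}{1+\eta}.
\end{equation}

\begin{corollary}\label{cor:sensitive}
For every $\mu$, the family $\cH_{\mu,cr/\eta}$ is $(r,cr,e^{-4\eta/c},\kappa_0)$-sensitive for $\mu$. Its exponent is at most $\frac{16}c\cdot\frac{1+\eta}{1-\eta}$.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:lsh}(a), the first bound of Lemma~\ref{lem:step} with $\theta=0$, and~\eqref{eq:params}.
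\end{proof}

For constants $c>16$ and small $\eta$, the two probabilities are distinct constants. No such family can be independent of the data, since it would give constant-size sketches with constant approximation, contrary to~\cite{AK10}.

\section{Near Neighbor Search for Ulam Distance}\label{sec:ann}

This section turns the hash family into three data structures.

\begin{theorem}\label{thm:ann}
Fix $c>16$, and let $\delta=(1-16/c)/8$ and $\xi=\delta^{-3}\ln(ec)/c$. For all $r>0$ and $N\ge3$, the $(c,r)$-near neighbor problem in $\bT_n$ has solutions with each of the following bounds, where the implied constants depend only on $c$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{clll}
 & Space & Query time & Preprocessing\\\hline
\textup{(a)} & $O((nN+N^{1+16/c})\log^2N)$ & $O(N^{16/c}\,n\log n\log^2N)$ & $\widetilde O(nN^{1+16/c})$\\
\textup{(b)} & $O(nN+N^{1+\xi}\log N)$ & $O(n\log n\log N)$ & $\widetilde O(nN^{1+\xi})$\\
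\textup{(c)} & $O(nN+N\log N)$ & $O(N^{\xi}\,n\log n\log N)$ & $\widetilde O(nN)$
\end{tabular}
\end{center}
\end{theorem}

For $c\ge32$ we have $\delta\ge1/16$, so $\xi=O(\log c/c)$ with an absolute constant.

\paragraph{Hash Trees.}
A \emph{hash tree} has a depth $T$, a scale $R$, and a budget $B\ge0$. It is a binary tree with edges labeled $0$ and $1$, in which each node $v$ of depth less than $T$ has a hash function $h_v$. For a string $\pi$, let $\err_v(\pi)$ count the proper ancestors $w$ of $v$ such that $h_w(\pi)$ differs from the label of the edge from $w$ toward $v$. Put
\[
P_v:=\{p\in P:\err_v(p)\le B\},
\]
and omit the nodes with $P_v=\emptyset$. If $B=0$, let $\mu_v$ be uniform on $P_v$. If $B>0$, let $\mu_v(p)$ be proportional to $\theta^{\err_v(p)}$ on $P_v$, for a parameter $\theta\in(0,1)$.

The tree is built level by level. At depth $t<T$ we draw one fresh parity test $\chi_t$ at scale $R$. Each node $v$ of that depth draws a pivot $\tau_v\sim\mu_v$ and uses $h_v(\pi)=\chi_t(G(\tau_v,\pi))$. Conditioned on the choices at smaller depths, $h_v$ therefore has law $\cH_{\mu_v,R}$.

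The dataset is stored once. A tree stores its $T$ parity tests, in $O(nT)$ space, and each node stores pointers to its pivot and its children. Building a tree takes time $O(n\log n)\cdot\sum_v|P_v|$. When $B=0$, the sets at each depth partition $P$, so $\sum_v|P_v|=(T+1)N$.

Whenever a query $q$ visits a node $v$ of depth less than $T$, it computes $d(q,\tau_v)$ and returns $\tau_v$ if this pivot is not far. Otherwise it evaluates $h_v(q)$. A visit costs $O(n\log n)$. In the proofs below, $p^*\in P$ is a fixed point with $d(q,p^*)\le r$.

\begin{proof}[Proof of Theorem~\ref{thm:ann}(a)]
Take
\[
B=0,\qquad\eta=\frac1{4\ln N},\qquad R=\frac{cr}\eta,\qquad T=\Bigl\lceil\frac{4\ln N}{\eta(1-2\eta)}\Bigr\rceil=O(\log^2N).
\]
Each node $v$ of depth $T$ stores $P_v$. The query starts at the root and always follows the edge labeled $h_v(q)$, stopping if that edge is missing. At depth $T$, it scans the stored set for a point that is not far.

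Let $Z_t=|P_v|$ if the query reaches a node $v$ of depth $t$, and $Z_t=0$ otherwise. The query continues past $v$ only if $\tau_v$ is far. Thus the second bound of Lemma~\ref{lem:step}, with $\theta=0$, gives $\E Z_{t+1}\le\kappa_0\E Z_t$. By~\eqref{eq:params}, $\ln(1/\kappa_0)\ge\eta(1-2\eta)/4$, and so $\E Z_T\le N\kappa_0^T\le1$. The query therefore examines at most $T+1$ points per tree in expectation.

The query succeeds if $q$ and $p^*$ have the same hash value at every node on the path of $p^*$. By Theorem~\ref{thm:lsh}(a) and~\eqref{eq:params}, this has probability at least $e^{-4\eta T/c}$. Since $1/(1-2\eta)\le1+4\eta$,
\[
\frac{4\eta T}c\le\frac{4\eta}c+\frac{16(1+4\eta)\ln N}c\le\frac{16\ln N}c+2 .
\]
Build $L=\lceil3e^2N^{16/c}\rceil$ independent trees, query them in turn, and abort after examining $10L(T+1)$ points. The failure probability is at most $e^{-3}+1/10<1/3$. The space is $O(nN+L(N+n)T)$, and the stated bounds follow.
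\end{proof}

The remaining two structures tolerate a limited number of disagreements between $q$ and $p^*$. Both use the parameters
\begin{equation}\label{eq:choice}
R=\frac{cr}\delta,\qquad\theta=1-\delta,\qquad T=\Bigl\lceil\delta^{-3}\ln\frac{4N}\delta\Bigr\rceil,\qquad K=(1+\delta)\frac{4\delta T}c .
\end{equation}

\begin{lemma}\label{lem:budget}
With the parameters in~\eqref{eq:choice}, the following hold.
\begin{description}
\item[(a)] For each $t\le T$, at most $M:=(ec)^{T/c}=O(N^\xi)$ binary strings of length $t$ have at most $K$ ones.
\item[(b)] Let $X$ and $Z$ be non-negative random variables with $\E X\le T\psi(8r)$ and $\E Z\le N\kappa_\theta^T$. With probability at least $\delta/2$, both $X\le K$ and $Z<\theta^K$.
\end{description}
\end{lemma}
\begin{proof}
Since $0<\delta<1/8$, we have $K\le T/c$. Part (a) follows from
\[
\sum_{i\le T/c}\binom Ti\le c^{T/c}\Bigl(1+\frac1c\Bigr)^T\le(ec)^{T/c}.
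\]
For (b), let $\omega=(1-\delta)/(1+\delta)$, and note that $\omega^2\ge(1-2\delta)^2\ge1-4\delta$. We use~\eqref{eq:params} with $\eta=\delta$, together with $\ln(1/\theta)\le\delta/(1-\delta)$ and $16/c=1-8\delta$, to get
\[
T\ln\frac1{\kappa_\theta}-K\ln\frac1\theta
\ \ge\ \frac{T\delta^2}4\Bigl(\omega-\frac{1-8\delta}\omega\Bigr)
\ \ge\ T\delta^3\ \ge\ \ln\frac{4N}\delta .
\]
Markov's inequality now gives $\Pr[Z\ge\theta^K]\le N\kappa_\theta^T\theta^{-K}\le\delta/4$. Since $\E X\le4\delta T/c$, it also gives $\Pr[X>K]\le1/(1+\delta)$. Finally, $\delta/(1+\delta)-\delta/4\ge\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ann}(b)]
Build a hash tree with the parameters in~\eqref{eq:choice} and budget $B=K$. For a fixed $p\in P$, a node is determined by the pattern of agreements and disagreements between $p$ and the labels on the path to it. By Lemma~\ref{lem:budget}(a), $p$ belongs to at most $M$ sets at each depth. Hence $\sum_v|P_v|\le(T+1)NM=O(N^{1+\xi}\log N)$, which bounds the number of nodes as well.

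The query follows the edges labeled $h_v(q)$ and inspects only pivots. If it reaches a node $v$ of depth $t$, let
\[
Z_t=\sum_{p\in P_v}\theta^{\err_v(p)},
\]
and otherwise let $Z_t=0$. The query continues past $v$ only if $\tau_v$ is far. In that case, the term of each $p$ with $h_v(p)\ne h_v(q)$ is either multiplied by $\theta$ or dropped. Lemma~\ref{lem:step}, applied to $\mu_v$, gives $\E Z_{t+1}\le\kappa_\theta\E Z_t$. So $\E Z_T\le N\kappa_\theta^T$.

Follow the path of $q$ without regard to the pivot tests, until it reaches depth $T$ or a missing edge. Let $X$ count the nodes $v$ on this path with $h_v(q)\ne h_v(p^*)$. By Theorem~\ref{thm:lsh}(a), $\E X\le T\psi(8r)$. If $X\le K$, then $p^*$ belongs to every set along the path, so the path reaches depth $T$. If in addition no pivot is returned, then $p^*$ contributes $\theta^X\ge\theta^K$ to $Z_T$.

By Lemma~\ref{lem:budget}(b), a pivot is therefore returned with probability at least $\delta/2$. Using $\lceil4/\delta\rceil$ independent trees lowers the failure probability to at most $e^{-2}$. The query makes $O(T)=O(\log N)$ visits in total.
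\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ann}(c)]
Build a hash tree with the parameters in~\eqref{eq:choice} and budget $B=0$. It takes $O((N+n)T)$ space. The query visits every node $v$ with $\err_v(q)\le K$, by depth-first search. By Lemma~\ref{lem:budget}(a), there are at most $(T+1)M$ such nodes.

Call a node \emph{live} if the pivots of all its proper ancestors are far, and let
\[
Z_t=\sum_{v\text{ live, of depth }t}|P_v|\,\theta^{\err_v(q)} .
\]
Consider a live node $v$ of depth $t$. Its children are live exactly when $\tau_v$ is far, and they then contribute
\[
\theta^{\err_v(q)}\sum_{p\in P_v}\theta^{\one[h_v(p)\ne h_v(q)]}
\]
to $Z_{t+1}$. Applying Lemma~\ref{lem:step} at each such node gives $\E Z_{t+1}\le\kappa_\theta\E Z_t$, and again $\E Z_T\le N\kappa_\theta^T$.

Let $v^*$ be the node of depth $T$ that contains $p^*$, and let $X=\err_{v^*}(q)$. Theorem~\ref{thm:lsh}(a) gives $\E X\le T\psi(8r)$. If $X\le K$ and no pivot is returned, then all ancestors of $v^*$ were visited. In that case $v^*$ is live and $Z_T\ge\theta^K$. By Lemma~\ref{lem:budget}(b), the query succeeds with probability at least $\delta/2$, and $\lceil4/\delta\rceil$ independent trees suffice.
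\end{proof}

\section{Conclusions and Open Questions}

Although the Ulam metric is provably far from $\ell_1$ on worst-case pairs, it is within a constant factor of $\ell_1$ on average over any distribution. The resulting hash functions give near neighbor search with an exponent of the same order as in Hamming space.

We do not know the best constant in Theorem~\ref{thm:avg}, and our data structures give nothing for $c\le16$. In Hamming space, polynomial space and query time polylogarithmic in $N$ are achievable for every $c>1$~\cite{KOR00}. Is the same true for permutations? Finally, Theorems~\ref{thm:avg}, \ref{thm:lsh}, and~\ref{thm:ann} rely only on the properties listed in Theorem~\ref{thm:map} and on fast distance computation. It would be interesting to know which other combinatorial metrics admit such an antisymmetric map.

\end{document}
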